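\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{introA}{Theorem \ref{galois} (torsion primes carry Galois representations)}
\newtheorem*{introB}{Theorem \ref{comparison} (comparison of analytic torsion)}
\newtheorem*{introC}{Theorem \ref{congruence} (twisted torsion detects congruences)}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\loc}{\mathcal{L}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Gt}{\widetilde{G}}
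\newcommand{\Dt}{\widetilde{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Numerical reciprocity for torsion]{A Numerical Reciprocity Law for Torsion on Arithmetic Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a numerical form of Langlands reciprocity for torsion in the cohomology of closed arithmetic hyperbolic manifolds of every odd dimension $2m-1$. The manifolds come from quadratic forms over totally real fields of even degree, and the coefficients are spinorial and regular. Every large prime $\ell$ dividing the new part of the Reidemeister torsion is shown to be the characteristic of a self-dual $2m$-dimensional Galois representation with the predicted determinant and weights. The proof identifies this torsion with equivariant analytic torsion on complex ball quotients, and shows that the regulators in the equivariant Cheeger--M\"uller theorem there measure congruences between automorphic forms and their duals.
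\end{abstract}

\maketitle
\setcounter{section}{-1}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This introduction has six parts.
\begin{itemize}
\item In \S\ref{examples}, we describe two sources of exceptional primes.
\item In \S\ref{motivation}, we recall what is known about reciprocity for torsion.
\item In \S\ref{difficulty}, we explain how the equivariant Cheeger--M\"uller theorem enters.
\item In \S\ref{results}, we state our results and their limitations.
\item \S\ref{outline} is an outline, and \S\ref{notation} collects notation.
\end{itemize}

\subsection{Two sources of exceptional primes}\label{examples}

\subsubsection{A real quadratic unit}
The fundamental unit $\varepsilon=(5+\sqrt{29})/2$ satisfies $\mathrm{N}(\varepsilon-1)=-5$. The newform of weight $2$, level $29$ and quadratic character has coefficients in $\Z[\sqrt{-5}]$. It differs from its complex conjugate, but the two are congruent modulo $\sqrt{-5}$. Its mod $5$ Galois representation is therefore induced from $\Q(\sqrt{29})$, which never happens in characteristic zero and weight $2$. This phenomenon was discovered by Shimura \cite[\S7.7]{Shi} and developed by Ohta, Koike and Hida; see \cite{Hi}.

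The number $|\mathrm{N}(\varepsilon-1)|$ is a Reidemeister torsion. It is the order of $H^1$ of a circle with monodromy $\varepsilon$, and this circle is a locally symmetric space for $\SO(1,1)$.

\subsubsection{Hyperbolic manifolds}
Replacing $\SO(1,1)$ by $\SO(2m-1,1)$ gives arithmetic hyperbolic manifolds of odd dimension. For suitable coefficients, their integral cohomology is finite and its order is exponential in the volume, by a theorem of Bergeron and Venkatesh \cite{BV}. This paper extends Shimura's phenomenon to the primes dividing these orders.

\subsection{Motivation: reciprocity for torsion}\label{motivation}
Torsion classes in the cohomology of arithmetic groups are expected to have Galois representations \cite{Ash}, \cite{BV}, \cite{CV}. Scholze \cite{Sch} constructed them for $\GL_n$ over totally real and CM fields, using the boundary of a Shimura variety. That method does not reach closed hyperbolic manifolds over a totally real field $F\ne\Q$. The Smith theory of Treumann and Venkatesh \cite{TV} applies only to the prime which is the order of a given automorphism.

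The Cheeger--M\"uller theorem sees all primes at once. Calegari and Venkatesh \cite{CV} used it to prove a numerical Jacquet--Langlands correspondence, and Lipnowski \cite{L1}, \cite{L2} used its equivariant version to prove a numerical form of base change; see also \cite{BL}. These results compare torsion on one manifold with torsion on another. We follow Lipnowski's strategy, but compare torsion with automorphic forms of \emph{characteristic zero} on a Shimura variety, whose Galois representations are known.

\subsection{The difficulty with regulators}\label{difficulty}
Our Shimura varieties are ball quotients for $\mathrm{U}(2m-1,1)$, and our automorphism is complex conjugation. These spaces have a great deal of rational cohomology and, at the primes of interest, no torsion. The equivariant Cheeger--M\"uller theorem then expresses twisted analytic torsion through the twisted regulators of \cite[Appendix B]{L1}. These are built from periods, and in general there is no reason for them to be algebraic.

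We choose a central character for which complex conjugation fixes no Hecke eigensystem in characteristic zero. An anti-invariant Hecke operator then matches the eigenspaces of conjugation, and the periods cancel. What remains is supported at the primes modulo which some eigensystem \emph{does} become invariant.

\subsection{Statement of main results}\label{results}
Let $F$ be a totally real field of even degree, and let $m\ge2$. Let $V$ be a quadratic space over $F$ of dimension $2m$, of signature $(2m-1,1)$ at one real place $v_0$ and positive definite at the others. Let $\delta$ be the quadratic character attached to $(-1)^m\det V$. Its sign at $v_0$ is opposite to its sign at the other real places.

Fix a lattice in $V$ and a finite set $S$ of finite places, containing those above $2$, outside which the lattice is unimodular. For $v\notin S$, let $K_v\subset\Spin(V_v)$ be the stabilizer of the lattice. For $v\in S$, let $K_v\subset\Spin(V_v)$ be any compact open subgroup which contains the central element $-1$ of the Clifford algebra and is normalized by an isometry of determinant $-1$.

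Let $\q\notin S$ be a prime with a totally negative generator $\varpi$ which is a square at every $v\in S$. Such primes have positive density. The CM field $E=F(\sqrt\varpi)$ is split at $S$, and $\q$ is the only prime which ramifies in it. Put
$$\Gamma=\Big(\Spin(V)(F)\cap\prod_{v\neq\q}K_v\Big)\Big/\{\pm1\},$$
and assume that $\Gamma$ is torsion-free. Let $s$ run over the faces of a chamber in the building of $\Spin(V_\q)$. The stabilizer $\Gamma_s$ defines a closed hyperbolic manifold $Y_s=\Gamma_s\backslash\mathbb{H}^{2m-1}$, of parahoric level at $\q$.

A \emph{weight} is a collection $a=(a_{v,1}>\dots>a_{v,m}>0)_{v\mid\infty}$ of elements of $\Z+\frac12$. Let $M^\pm_{a_v}$ be the irreducible representation of $\Spin(V_v)$ with infinitesimal character $(a_{v,1},\dots,\pm a_{v,m})$, and put $M_a=\bigotimes_v(M^+_{a_v}\oplus M^-_{a_v})$. Since $[F:\Q]$ is even, $\Gamma$ acts on $M_a$. The smallest weight gives the tensor product of the spin representations. A $\Q$-rational representation $M$ of $\mathrm{Res}_{F/\Q}\Spin(V)$ is \emph{spinorial} if $M_\C$ is a sum of representations $M_a$; these $a$ are its weights.

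The Cartan involution interchanges $M^\pm_{a_{v_0}}$, so $H^*(Y_s,M)=0$ \cite[II.6.12]{BW}. Choose $\Gamma_s$-stable lattices $L_s\subset M$ and define the \emph{$\q$-new Reidemeister torsion}
$$RT^{\mathrm{new}}(\Gamma,M)=\prod_s\prod_i|H^i(Y_s,L_s)|^{(-1)^{i+1+\dim s}}.$$
By \cite{BV}, its logarithm grows in proportion to the volume along exhausting towers.

\begin{introA}
There are a constant $C$ and a level $U$ for the unitary group of $V\otimes_FE$, depending only on $\Gamma$, with the following property. Let $M$ be spinorial and let $\ell$ be a prime. Suppose that every weight $a$ of $M$ satisfies
\begin{equation}\label{regular}
a_{v,j}-a_{v,j+1}\ge C,\qquad a_{v,m}\ge C,\qquad \ell>Ca_{v,1}\qquad\text{for all }v,j.
\end{equation}
If $\ord_\ell RT^{\mathrm{new}}(\Gamma,M)\neq0$, then for some weight $a$ of $M$ there is a representation $r:\mathrm{Gal}(\overline E/E)\to\GL_{2m}(\Qbar_\ell)$, automorphic of level $U$ and crystalline above $\ell$ with Hodge--Tate weights $m-\frac12\pm a_{v,j}$, whose semisimplified reduction satisfies
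\begin{equation}\label{selfdual}
\bar r^{\,c}\cong\bar r\cong\bar r^{\vee}\otimes\bar\epsilon^{\,1-2m},\qquad\det\bar r=\delta\,\bar\epsilon^{\,m(1-2m)}.
\end{equation}
\end{introA}

Here $c$ is complex conjugation and $\epsilon$ is the cyclotomic character. If $\bar r$ is irreducible, \eqref{selfdual} says that it is orthogonal and extends to $F$. Such representations, with these weights and this discriminant, are what reciprocity predicts for torsion on the $Y_s$.

The conclusion is a strong condition on $\ell$. The representations $r$ which we construct have determinant $\delta\epsilon^{m(1-2m)}$ and are never self-dual. For given $a$, they satisfy \eqref{selfdual} for only finitely many $\ell$ (Proposition \ref{nonselfdual}). Theorem \ref{eigensystem} is a version for all weights, valid for all $\ell$ outside a finite set independent of $M$.

The proof rests on two results. Write $\tau$ for analytic torsion and $\tau_g$ for its twisted version.

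\begin{introB}
There are compact ball quotients $X_i$ of complex dimension $2m-1$, antiholomorphic automorphisms $g_i$ of finite order, and $c_i\in\Qbar$, such that for every weight $a$,
$$\sum_s(-1)^{\dim s}\log\tau(Y_s,M_a)=c(a)\sum_{i=1}^kc_i\log\tau_{g_i}(X_i,\mathcal W_a)$$
with $c(a)\in\Qbar^\times$. The flat bundles $\mathcal W_a$ are defined in \S\ref{ball}.
\end{introB}

\begin{introC}
Let $g$ be an automorphism of finite order prime to $\ell$ which acts on a Hecke algebra by an involution, as in \S\ref{regulators}. If no mod $\ell$ eigensystem is invariant, then $\log\tau_g$ is a $\Qbar$-linear combination of logarithms of algebraic numbers which are units at $\ell$.
\end{introC}

Baker's theorem on linear forms in logarithms lets us pass from these statements to divisibility by $\ell$.

Like the theorems of \cite{CV} and \cite{L2}, ours is numerical. We do not prove that the Frobenius traces of $\bar r$ are the Hecke eigenvalues of a given torsion class. Primes which cancel in the alternating product are not detected. We also prove nothing about the size of the prime factors of $RT^{\mathrm{new}}$.

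\subsection{Outline}\label{outline}
\begin{itemize}
\item In \S\ref{cm}, we recall the Cheeger--M\"uller theorems that we need.
\item In \S\ref{regulators}, we relate twisted regulators to congruences.
\item In \S\ref{ball}, we apply this to ball quotients.
\item In \S\ref{endoscopy}, we exhibit $\SO(V)$ as an inner form of a twisted endoscopic group of the unitary group.
\item In \S\ref{matching}, we construct matching test functions.
\item In \S\ref{conclusion}, we compare trace formulas and prove the main theorems.
\end{itemize}

\subsection{Notation used throughout}\label{notation}
\begin{itemize}
\item $\Qbar\subset\C$. The adeles and finite adeles of $F$ are $\A$ and $\A_f$.
\item $\eta$ is the quadratic character of $E/F$.
\item $G$ is the unitary group of $V\otimes_FE$, and $Z$ is its center. We put $\sigma=1\otimes c$. Then $\Gt=G\sigma$ is the variety of antilinear isometries, and $G^+=G\sqcup\Gt$ is a group. For an $F$-algebra $A$, we write $G^+(A)$ for $G(A)\sqcup\Gt(A)$.
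\item For a quadratic character $\delta'$ of $F^\times\backslash\A^\times$, define the character $\omega_{\delta'}$ of $Z(F)\backslash Z(\A)$ by $\omega_{\delta'}(x/\bar x)=\delta'(x\bar x)$. We put $\omega=\omega_\delta$.
\item $H=\GSpin(V)$, and $H^*$ is its quasi-split inner form. The spinor norm $\nu$ satisfies $\nu(z)=z^2$ for scalars $z$.
\item $\Lambda_\ell\subset\C$ is the $\Qbar$-span of the numbers $\log|u|$, where $u\in\Qbar^\times$ is a unit at all places above $\ell$.
\end{itemize}

\section{The equivariant Cheeger--M\"uller theorem}\label{cm}

\begin{itemize}
\item In \S\ref{defs}, we define the two kinds of twisted torsion.
\item In \S\ref{cmstatements}, we state the theorems which compare them.
\end{itemize}

\subsection{Definitions}\label{defs}
Let $X$ be a closed Riemannian manifold, and let $\mathcal F$ be a flat complex bundle with a Hermitian metric $h^{\mathcal F}$. Let $g$ act isometrically on $(X,\mathcal F)$, with $g^n=1$. If $\Delta_j$ is the Laplacian on $\mathcal F$-valued $j$-forms, put
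$$\mu_g(\lambda)=\sum_j(-1)^jj\,\tr\big(g\mid\ker(\Delta_j-\lambda)\big),\qquad
\log\tau_g=\frac12\,\frac{d}{ds}\Big|_{s=0}\sum_{\lambda>0}\mu_g(\lambda)\lambda^{-s}.$$
We omit $g$ when $g=1$.

Call $h$ a \emph{test function} if $h(x^2)$ is the Fourier transform of an even function in $C_c^\infty(\R)$, and put
$$\Theta_g(X,\mathcal F;h)=\sum_{\lambda\ge0}\mu_g(\lambda)h(\lambda).$$
By Fourier inversion, a linear relation among the $\Theta_g$ which holds for all $h$ implies the same relation among the $\mu_g$, and hence among the $\log\tau_g$.

Invariant Morse--Smale data give a metrized complex $C^i=\bigoplus_{\mathrm{ind}(x)=i}\mathcal F_x$. We give its cohomology the $L^2$-metric on harmonic forms. A subscript $\zeta$ will denote the $\zeta$-eigenspace of $g$. The twisted Reidemeister torsion is defined by
$$\log RT_g=\sum_{\zeta^n=1}\zeta\log RT(C^\bullet_\zeta).$$

\subsection{Statements}\label{cmstatements}
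The signs below depend only on conventions. Let $\theta_g=\tr\big(g\,(h^{\mathcal F})^{-1}\nabla h^{\mathcal F}\big)$, a $1$-form on the fixed set $X^g$.

\begin{thm}[M\"uller \cite{Mu}]\label{muller}
If $L$ is a unimodular, rationally acyclic local system of free abelian groups on a closed manifold $Y$ of odd dimension, then
$$\log\tau(Y,L_\C)=\pm\sum_i(-1)^i\log|H^i(Y,L)|.$$
\end{thm}

\begin{thm}[Bismut--Zhang \cite{BZ}; see {\cite[Appendix B]{L1}}]\label{bz}
Suppose that $\theta_g=0$ and that every component of $X^g$ has odd dimension. Then there are invariant Morse--Smale data, with Hessian positive definite on the normal bundle of $X^g$, for which $\log\tau_g=\pm\log RT_g$.
\end{thm}

Indeed, such data exist by \cite[Theorems 1.8 and 1.10]{BZ}. The error term in \cite[Theorem 0.2]{BZ} then consists of an integral against $\theta_g$ and a linear combination of the Euler characteristics of the components of $X^g$.

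\section{Twisted regulators and congruences}\label{regulators}

\begin{itemize}
\item In \S\ref{cancel}, we show that the periods in the twisted regulator cancel.
\item In \S\ref{bakersection}, we recover divisibility from logarithms.
\end{itemize}

\subsection{Cancellation of periods}\label{cancel}
Let $n$ be even and prime to $\ell$. Let $N\subset\C$ be a number field containing the $n$th roots of unity. The ring $R=O_N\otimes\Z_{(\ell)}$ is a principal ideal domain. Suppose that $\mathcal F=\loc\otimes_R\C$ for a $g$-equivariant local system $\loc$ of free $R$-modules.

Let $\T\subset\End_RH^*(X,\loc)$ be a commutative $R$-algebra of endomorphisms of degree zero. We assume that conjugation by $g$ induces an involution $\iota$ of $\T$, and that $\T$ acts on harmonic forms by normal operators.

\begin{thm}\label{congruence}
Assume the hypotheses of Theorem \ref{bz}. If no ring homomorphism $\T\to\Fbar_\ell$ is $\iota$-invariant, then $\log\tau_g(X,\mathcal F)\in\Lambda_\ell$.
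\end{thm}

\begin{proof}
Write $\T=\T^+\oplus\T^-$ for the eigenspaces of $\iota$. We first find a unit $t\in\T^-$. By hypothesis, no maximal ideal of $\T$ contains $\T^-$. So for each of the finitely many maximal ideals $\mathfrak n$ of $\T^+$, there is $t_{\mathfrak n}\in\T^-$ with $t_{\mathfrak n}^2\notin\mathfrak n$. Choose $t\in\T^-$ congruent to $t_{\mathfrak n}$ modulo $\mathfrak n\T^-$ for every $\mathfrak n$. Then $t^2$ is a unit.

Let $C^\bullet$ be the Morse--Smale complex of $\loc$ from Theorem \ref{bz}, and let $H^\bullet$ be its cohomology. Both are the direct sums of their $g$-eigenspaces over $R$. For a metrized $R$-module $A$, let $\mathrm{v}(A)\in\C/\Lambda_\ell$ be the logarithm of the volume of an $R$-basis of $A/A_{\mathrm{tors}}$. Let $d^i_\zeta$ generate the Fitting ideal of the torsion of $H^i_\zeta$. Putting the differentials in Smith normal form gives
\begin{equation}\label{threeterms}
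\pm\log RT_g\equiv\sum_i(-1)^i\sum_\zeta\zeta\,\Big(\log|d^i_\zeta|-\mathrm{v}(H^i_\zeta)+\mathrm{v}(C^i_\zeta)\Big)\pmod{\Lambda_\ell}.
\end{equation}
We show that each of the three terms contributes zero.

\emph{Torsion.} The operator $t$ is an isomorphism $H^i_\zeta\to H^i_{-\zeta}$. So $d^i_\zeta/d^i_{-\zeta}\in R^\times$, and the terms for $\zeta$ and $-\zeta$ cancel.

\emph{Regulators.} The same isomorphism carries a basis to a basis, and multiplies its volume by $\det(t^*t\mid H^i_\zeta\otimes\C)^{1/2}$. Since $t$ is normal, $(t^*t)^2=(t^2)^*t^2$, so this factor is $|\det(t^2\mid H^i_\zeta\otimes\C)|^{1/2}$. The last determinant lies in $R^\times$. Hence $\mathrm{v}(H^i_\zeta)=\mathrm{v}(H^i_{-\zeta})$.

\emph{Cochains.} The module $C^i$ is an orthogonal sum over the $g$-orbits of critical points. For an orbit of size $k>1$, the $\zeta$-eigenspace depends up to isometry only on $\zeta^k$. The $k$th roots of unity sum to zero, so such an orbit contributes nothing.

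A fixed critical point $x$ contributes $(-1)^{\mathrm{ind}(x)}w(x)$, where $w(x)=\sum_\zeta\zeta\,\mathrm{v}(\loc_{x,\zeta})$. If we transport bases along a path in $X^g$, the derivative of this sum is $\frac12\theta_g=0$. So $w$ is constant on each component of $X^g$. The index of $x$ in $X$ equals its index in $X^g$. Each component therefore contributes a multiple of its Euler characteristic, which is zero.
\end{proof}

\begin{rem}
That the failure of a lattice to split into Hecke eigenspaces measures congruences is an idea of Hida. Ratios of untwisted regulators are related to congruences in \cite{CV}.
\end{rem}

\subsection{From logarithms to primes}\label{bakersection}
\begin{lem}\label{baker}
If $x$ is a positive rational number with $\log x\in\Lambda_\ell$, then $\ord_\ell x=0$.
\end{lem}

\begin{proof}
We can write $\log x$ as a $\Qbar$-combination of $\Q$-linearly independent numbers $\log u_j$, where the $u_j$ are positive algebraic numbers which are units above $\ell$. By Baker's theorem \cite[Theorem 2.1]{Ba}, logarithms of algebraic numbers which are linearly dependent over $\Qbar$ are linearly dependent over $\Q$. So a positive power of $x$ is a product of powers of the $u_j$.
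\end{proof}

\section{Complex conjugation on ball quotients}\label{ball}

\begin{itemize}
\item In \S\ref{ballsetup}, we verify the hypotheses of Theorem \ref{congruence} for ball quotients.
\item In \S\ref{charzero}, we show that there are no invariant eigensystems in characteristic zero.
\end{itemize}

\subsection{The spaces and their automorphisms}\label{ballsetup}
The group $G$ is anisotropic. Its symmetric space $\B$ is the complex ball of dimension $2m-1$.

For a weight $a$, let $W_{a_v}$ be the irreducible algebraic representation of $G(F_v)$ with infinitesimal character $(a_{v,1},\dots,a_{v,m},-a_{v,m},\dots,-a_{v,1})$. It is self-dual and trivial on the center. It extends to $G^+(F_v)$ in two ways, and \eqref{characters} below selects one. Put $W_a=\bigotimes_vW_{a_v}$. For the smallest weight, $W_a$ is trivial.

Let $U\subset G(\A_f)$ be a compact open subgroup with neat image in the adjoint group, such that $\omega$ is trivial on $U\cap Z(\A_f)$. Put
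$$X_U=G(F)\backslash\B\times G(\A_f)/UZ(\A_f)=G^+(F)\backslash\B\times G^+(\A_f)/UZ(\A_f).$$
Let $\mathcal W_a$ be the flat bundle on $X_U$ with fiber $W_a$ on which $Z(\A_f)$ acts by $\omega$, with its usual admissible metric. Its cohomology is made up of the cohomological automorphic representations of weight $a$, level $U$ and central character $\omega$.

Let $\gamma\in\Gt(\A_f)$ normalize $U$ and have a power in $U$. Right translation by $\gamma$ is an isometry $g$ of $(X_U,\mathcal W_a)$ of finite even order. We assume that $U$ is the stabilizer of the lattice and that $\gamma=\sigma$ at all places outside $S\cup\{\q\}$.

For $N$ large, $W_a$ is defined over $N$. A lattice in $W_a\otimes\Q_\ell$ stable under the compact group generated by $U_\ell$ and $\gamma_\ell$ defines a $g$-equivariant local system $\loc_a\subset\mathcal W_a$ of $R$-modules.

Let $\T$ be generated by the spherical Hecke operators at the places $v\notin S$, $v\nmid\ell$, which split in $E$. They are normal operators. Conjugation by $g$ acts on them through the automorphism $x\mapsto{}^tx^{-1}$ of $\GL_{2m}(F_v)$. We therefore call an $\iota$-invariant eigensystem \emph{self-dual}.

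\begin{prop}\label{ballunit}
Suppose that $\ell$ is prime to the order of $g$, and that no self-dual mod $\ell$ eigensystem occurs in $H^*(X_U,\loc_a)$. Then $\log\tau_g(X_U,\mathcal W_a)\in\Lambda_\ell$.
\end{prop}

\begin{proof}
We check the hypotheses of Theorem \ref{bz}. The map $g$ is antiholomorphic and the complex dimension is odd, so $g$ reverses orientation. Its fixed components have odd codimension, and hence odd dimension.

Let $K_\infty$ be the standard maximal compact subgroup and $\p$ the tangent space. At a fixed point, $g$ acts on the fiber by some $k\in K_\infty\sigma$. For $Y\in\p$, the value $\theta_g(Y)$ is a multiple of $\tr(kY\mid W_a)$. The element $\mathrm{diag}(1,\dots,1,-1)\in G(F_{v_0})$ commutes with $k$ and conjugates $Y$ to $-Y$. So $\theta_g=0$.
\end{proof}

\subsection{Characteristic zero}\label{charzero}
Suppose that $a$ satisfies the first two inequalities of \eqref{regular} with $C\ge2$, so that $W_a$ has regular highest weight. Let $\pi$ contribute to $H^*(X_U,\mathcal W_a)$. Then $\pi_\infty$ is in the discrete series.

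By \cite[Corollaire 5.3]{La2}, $\pi$ has a base change $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_k$ to $\GL_{2m}/E$, compatible with $\pi$ at the archimedean and unramified places. Each $\Pi_i$ satisfies $\Pi_i^c\cong\Pi_i^\vee$, and is cuspidal by regularity. The central character of $\Pi$ is $\delta\circ\mathrm N_{E/F}$.

By \cite{CH}, there is an associated Galois representation $r_\pi$, and
\begin{equation}\label{polarized}
r_\pi^c\cong r_\pi^\vee\otimes\epsilon^{1-2m},\qquad\det r_\pi=\delta\,\epsilon^{m(1-2m)}.
\end{equation}
If $\ell$ is prime to $S$ and $\q$, then $r_\pi$ is crystalline with Hodge--Tate weights $m-\frac12\pm a_{v,j}$.

\begin{prop}\label{nonselfdual}
The eigensystem of $\pi$ is not self-dual. Consequently, for fixed $U$ and $a$, there are only finitely many primes modulo which the eigensystem of some such $\pi$ is self-dual.
\end{prop}

\begin{proof}
Suppose it is self-dual. Then $\Pi$ and $\Pi^\vee\cong\Pi^c$ agree at almost all split places, and they automatically agree at inert places. So $\Pi\cong\Pi^\vee$, and duality permutes the $\Pi_i$.

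The pairs which are interchanged contribute trivially to the central character. A self-dual $\Pi_i$ is $c$-invariant, so it is the base change of a representation $\Sigma_i$ over $F$ \cite{AC}. At each real place, the parameter of $\Sigma_i$ is a sum of representations $\mathrm{Ind}_{W_\C}^{W_\R}(z/\bar z)^b$ with $b\in\Z+\frac12$. These have trivial determinant.

Hence $\delta\circ\mathrm N=\psi\circ\mathrm N$ for a character $\psi$ which is trivial at infinity. Then $\delta$ equals $\psi$ or $\psi\eta$, so it has the same sign at all real places. This is a contradiction.

For the last statement, there are finitely many $\pi$, and each has a nonzero eigenvalue for some operator $T-\iota T$.
\end{proof}

\section{Twisted endoscopy for the unitary group}\label{endoscopy}

We use the theory of \cite{KS} in the formulation of \cite{MW}, for the twisted space $\Gt$.
\begin{itemize}
\item In \S\ref{datum}, we describe the relevant endoscopic data.
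\item In \S\ref{factors}, we recall the properties of their transfer factors.
\item In \S\ref{inputs}, we state the theorems of endoscopy which we use.
\end{itemize}

\subsection{The endoscopic data}\label{datum}
The dual group is $\GL_{2m}(\C)$. The dual automorphism is $\hat\theta(x)=J\,{}^tx^{-1}J^{-1}$, where $J$ is antidiagonal with alternating signs. The elements of $W_F\setminus W_E$ also act by $\hat\theta$.

Put $\hat s=J^{-1}$. Then $\hat s\hat\theta$ acts by $x\mapsto{}^tx^{-1}$, and $\hat s\,\hat\theta(\hat s)=-1$. The centralizer of $\hat s\hat\theta$ in ${}^LG$ consists of the elements
$$(x,w)\quad(w\in W_E),\qquad\quad(x\hat s,w)\quad(w\notin W_E),\qquad\text{with }x\in\mathrm O_{2m}(\C).$$
For a quadratic character $\delta'$, the condition $\det x=\delta'(w)$ defines an elliptic endoscopic datum $\mathbf H_{\delta'}$. Its group is the quasi-split $\SO_{2m}$ of discriminant $\delta'$. Up to equivalence, these are all the data with semisimple element $\hat s\hat\theta$.

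Send the elements above to $(x,w)$ and $(\sqrt{-1}\,x,w)$ respectively. This embeds the datum $\mathbf H_\delta$ in ${}^LH^*\subset\mathrm{GO}_{2m}(\C)\times W_F$, as the subgroup on which the multiplier equals $\eta(w)$. We may therefore use $H^*$ as the auxiliary group. Transfers to $\mathbf H_\delta$ are then functions on $H^*$ which transform under scalars by $\eta$.

\subsection{Norms and transfer factors}\label{factors}
An element $\gamma\in\Gt$ is strongly regular exactly when $\gamma^2$ has distinct eigenvalues. The automorphism which preserves a pinning is induced by an antilinear isometry of square $-1$. So the norms of $\gamma$ are the elements of $H^*$ whose image in $\SO_{2m}$ has the eigenvalues of $-\gamma^2$.

The product of an orthogonal basis of $V$ is a central $F$-point of $H$, and hence of $H^*$, lying over $-1\in\SO_{2m}$. We translate all transfers by it, which does not affect the stable trace formula. From now on, the norms of $\gamma$ have the eigenvalues of $\gamma^2$.

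Fix $y\in\Spin(V)(F)$ in general position. Let $\gamma_0=\bar y\sigma$, where $\bar y\in\SO(V)$ is the image of $y$. Let $\beta_0\in H^*(F)$ be stably conjugate to $y^2$. Normalize the local transfer factors by $\Delta_v(\beta_0,\gamma_0)=1$. As in \cite{MW}, Weyl discriminants are included in the orbital integrals and not in $\Delta_v$. We need the following properties.

\begin{itemize}
\item[(T1)] If $\beta\in H^*(F)$ is a norm of a strongly regular $\gamma\in\Gt(F)$, then $\prod_v\Delta_v(\beta,\gamma)=1$ \cite[\S7.3]{KS}.
\item[(T2)] At a finite place, the values of $\Delta_v$ are roots of unity. This follows from the definition, because the data of \S\ref{datum} have finite order and the $\chi$-data can be chosen of finite order.
\item[(T3)] At a real place, $\Delta_v(\exp Y,\exp(Y/2)\sigma)$ is locally constant for $Y$ in a Cartan subalgebra of $\mathfrak{so}(V_v)$, wherever it is defined. Indeed, the logarithmic derivative of a real transfer factor is a linear form which vanishes on the derived algebras \cite[I.2.8]{MW}.
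\item[(T4)] Transfers are invariant under the automorphisms of the local datum \cite[I.1.5, I.2.6]{MW}.
\end{itemize}

We make (T4) explicit. A reflection in $\mathrm O_{2m}(\C)$ is an automorphism of the datum. It acts on functions by $\varphi\mapsto b_v\,\varphi\circ\alpha$. Here $\alpha$ is the outer automorphism of $H^*$ which fixes the scalars, and $b_v=\Delta_v(\alpha\beta_0,\gamma_0)^{-1}$.

If $v$ does not split in $E$, then the automorphism group modulo $\SO_{2m}(\C)$ is generated by this reflection and the scalar $\sqrt{-1}$. The scalar multiplies the elements over $w$ by $\eta(w)$. It therefore acts by $\varphi\mapsto b'_v\,(\eta_v\circ\nu)\varphi$ for a constant $b_v'$. Some transfer has nonzero stable orbital integral at $\beta_0$, and $\nu(\beta_0)=1$. So $b'_v=1$.

\begin{defn}
A function $f$ on $\Gt(F_v)$ \emph{matches} a function $\varphi$ on $H(F_v)$ if the transfer of $f$ to $\mathbf H_\delta$ has the same stable orbital integrals as the usual transfer $\varphi^*$ of $\varphi$ to $H^*$.
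\end{defn}

\subsection{The theorems that we use}\label{inputs}
\begin{itemize}
\item[(E1)] \emph{Transfer and the fundamental lemma.} Transfers exist at every place \cite[I.2]{MW}. At an unramified place, the characteristic function of a hyperspecial subspace has zero transfer to every ramified datum \cite[VII.2]{MW}. The transfer of spherical functions to an unramified datum is given by the Satake isomorphism \cite{LMW}, \cite{LW}.

\item[(E2)] \emph{Stabilization} \cite[X.8]{MW}. For $f\in C_c^\infty(\Gt(\A))$,
$$\tr\big(f\mid L^2(G(F)\backslash G(\A))\big)=\sum_{\mathbf H}i(\mathbf H)\,S^{\mathbf H}(f^{\mathbf H}).$$
The sum runs over elliptic data, the $i(\mathbf H)$ are positive rational numbers, and the $S^{\mathbf H}$ are the stable trace formulas. The same holds for the groups $H$ and $\Spin(V)$, where the principal datum has coefficient $1$. Since our groups are anisotropic, only elliptic terms occur on the left; for these see also \cite{La1}. The weighted fundamental lemma assumed in \cite{MW} is now available \cite{HD}.

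\item[(E3)] \emph{Split places} \cite[Corollary 2.1.2]{A}. If $v$ is finite and split in $E$, then $\Gt(F_v)$ is the twisted $\GL_{2m}$. Every $\alpha$-invariant stable orbital integral on the quasi-split $\SO_{2m}(F_v)$ is a transfer.

\item[(E4)] \emph{Cuspidal functions} \cite[I.4.11]{MW}. At a finite place, transfer identifies the orbital integrals of cuspidal functions on $\Gt(F_v)$ with a direct sum over the elliptic data. The summand for $\mathbf H$ consists of the stable orbital integrals of cuspidal functions which are invariant under $\mathrm{Aut}(\mathbf H)$. Cuspidal functions have zero transfer to non-elliptic data.

\item[(E5)] \emph{Euler--Poincar\'e functions} \cite[\S2]{Ko}. For a semisimple $p$-adic group, let
$$EP=\sum_s(-1)^{\dim s}\,\mathrm{sgn}_s/\vol(\mathrm{Stab}(s)).$$
The sum runs over orbits of faces of the building, and $\mathrm{sgn}_s$ is the orientation character of $\mathrm{Stab}(s)$, extended by zero. The regular orbital integrals of $EP$ vanish off the elliptic set. On that set they equal $1$, if tori have volume one and the Weyl discriminant is omitted. In particular, $EP$ has zero transfer to every proper endoscopic datum.
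\end{itemize}

\section{Matching test functions}\label{matching}

\begin{itemize}
\item In \S\ref{real}, we show that the functions which compute analytic torsion on real and complex hyperbolic space match.
\item In \S\ref{finite}, we match the level structure of $\Gamma$ with a combination of automorphisms of finite order.
\end{itemize}

\subsection{The real places}\label{real}
Let $h$ be a test function. Let $k_j$ be the convolution kernel of $h(\Delta_j)$ on $W_a$-valued forms on $\B$. It is a smooth function on $G^+(F_\infty)$ with values in $\End(\wedge^j\p^*\otimes W_a)$. It has compact support by finite propagation speed. Let $f_h$ be the restriction of $\sum_j(-1)^jj\tr k_j$ to $\Gt(F_\infty)$.

Define $\varphi_h$ on $\Spin(V)(F_\infty)$ in the same way, using $M_a$ and $\mathbb H^{2m-1}$. Extend it to $H(F_\infty)$ by $\eta_\infty$ on the scalars and by zero on the remaining components. This is possible because each local $-1$ acts on $M_a$ by $-1$. Both $f_h$ and $\varphi_h$ are products over the real places, and only the factor at $v_0$ depends on $h$.

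We scale the two metrics so that the Casimir operators act by $\sum b_j^2$, up to an additive constant, on the infinitesimal characters $(b,-b)$ and $b$ respectively.

We record the characters that we need. Let $Y$ lie in a Cartan subalgebra of $\mathfrak{so}_{2n}$ and have eigenvalues $\pm Y_1,\dots,\pm Y_n$. For half-integers $b_1>\dots>b_n>0$, put
\begin{gather*}
P_b(Y)=\det\big(2\cosh(b_jY_k)\big)_{j,k},\qquad D(Y)=\prod_{j<k}(2\cosh Y_j-2\cosh Y_k),\\
\Dt(Y)=D(Y)\prod_k2\cosh(Y_k/2).
\end{gather*}
Weyl's character formula and its twisted version \cite{J} give
\begin{equation}\label{characters}
\tr(\exp Y\mid M_b^+\oplus M_b^-)=\frac{P_b(Y)}{D(Y)},\qquad
\tr(\exp(Y/2)\sigma\mid W_b)=\frac{P_b(Y)}{\Dt(Y)}.
\end{equation}
The two numerators are the same. On the compact twisted group $\mathrm U(2n)\sigma$, the functions $P_b/\Dt$ form an orthonormal basis of the class functions.

\begin{prop}\label{realmatching}
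For each real place $v$ there is $c_v\in\Qbar^\times$, independent of $h$, such that $f_{h,v}$ matches $c_v\varphi_{h,v}$.
\end{prop}

\begin{proof}
First let $v=v_0$. Write $Y=(t,i\vartheta)$, with $t\in\R$ and $\vartheta\in(-\pi,\pi)^{m-1}$, and put $\gamma(Y)=\exp(Y/2)\sigma$.

\emph{Step 1: conjugacy classes.} Let $\gamma$ be strongly regular. The eigenvalues of $\gamma^2$ are distinct and come in inverse pairs, so none is $\pm1$. The antilinear map $\gamma$ sends each eigenline to the line with the conjugate eigenvalue.

If $\gamma^2$ were elliptic, its unique negative eigenline would be $\gamma$-stable, and so would have eigenvalue $\pm1$. Hence $\gamma^2$ is loxodromic. Its two isotropic eigenlines are $\gamma$-stable, so they have positive eigenvalues $e^{\pm t}$. The other eigenlines are interchanged in pairs. It follows that $\gamma$ is conjugate to some $\gamma(Y)$, and that its conjugacy class is determined by the eigenvalues of $\gamma^2$.

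Thus the sum defining the transfer has at most one term. The norms are the scalar multiples of the classes of the elements $\exp Y$. These are exactly the $\Gt$-regular classes which meet $\R^\times\Spin(2m-1,1)$.

\emph{Step 2: principal series.} This computation follows Fried's for real hyperbolic space \cite{Fr}. Let $M_0AN_0$ be a $\sigma$-stable minimal parabolic subgroup of $\mathrm U(2m-1,1)$, where $M_0=\mathrm U(1)\times\mathrm U(2m-2)$. The $\sigma$-stable irreducible representations of $M_0$ are the $W_b$, with $b$ of length $m-1$. Let $\pi_{b,u}$ be the principal series attached to $W_b$ and to the character $e^{iut}$ of $A$.

As a module for $M_0\rtimes\langle\sigma\rangle$, we have $\p\cong\mathfrak a\oplus\mathfrak n_0$, with trivial action on $\mathfrak a$. Hence
$$\sum_j(-1)^jj\wedge^j\p=-\sum_j(-1)^j\wedge^j\mathfrak n_0.$$
Now $\mathfrak n_0=\C^{2m-2}\oplus i\R$, and $\sigma$ acts on it by complex conjugation. So
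$$\det\big(1-\gamma(0,i\vartheta)\mid\mathfrak n_0\big)=2\prod_k(2-2\cos\vartheta_k)=\Dt(0,i\vartheta)/\Dt(i\vartheta).$$
Write $a=a_{v_0}$, and let $a^{(j)}$ be $a$ with $a_j$ omitted. By \eqref{characters}, the trace of $\gamma(0,i\vartheta)$ on $\sum_j(-1)^jj\wedge^j\p^*\otimes W_a$ is
$$-\frac{P_a(0,i\vartheta)}{\Dt(i\vartheta)}=2\sum_{j=1}^m(-1)^j\,\frac{P_{a^{(j)}}(i\vartheta)}{\Dt(i\vartheta)}.$$
By Kuga's lemma, the Laplacian acts on the $\pi_{a^{(j)},u}$-component by $u^2+a_j^2$. Frobenius reciprocity now gives
\begin{equation}\label{pstrace}
\tr\pi_{b,u}(f_{h,v_0})=\begin{cases}2(-1)^j\,h(u^2+a_j^2)&\text{if }b=a^{(j)},\\0&\text{if $b$ is not of this form.}\end{cases}
\end{equation}

For $\Spin(2m-1,1)$ we have $M_0=\Spin(2m-2)$ and $\mathfrak n_0=\R^{2m-2}$. The determinant is now $D(0,i\vartheta)/D(i\vartheta)$. The same computation shows that \eqref{pstrace} is also the trace of $\varphi_{h,v_0}$ on the principal series attached to either of $M_b^\pm$.

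\emph{Step 3: orbital integrals.} By Harish-Chandra's descent formula, a normalized orbital integral equals the normalized orbital integral of the constant term on the Levi subgroup. The traces \eqref{pstrace} are the Fourier coefficients of this constant term. Put
$$B(Y)=\sum_j(-1)^jP_{a^{(j)}}(i\vartheta)\cdot\frac1{2\pi}\int_\R h(u^2+a_j^2)e^{iut}\,du.$$
Give the centralizers the product of $dt$ and a probability measure. Up to nonzero algebraic constants, the square roots of the Weyl discriminants of the two Levi subgroups are $|\Dt(i\vartheta)|$ and $|D(i\vartheta)|$. Up to such constants, Fourier inversion gives
$$I(\gamma(Y),f_{h,v_0})=\frac{|\Dt(i\vartheta)|}{\Dt(i\vartheta)}B(Y),\qquad I(\exp Y,\varphi_{h,v_0})=\frac{|D(i\vartheta)|}{D(i\vartheta)}B(Y).$$
Since $|\vartheta_k|<\pi$, the two signs agree. The second integral is also the stable orbital integral, because its stable class is a single conjugacy class. The two centralizers are isogenous, so passing to compatible measures changes the constants by an algebraic factor.

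\emph{Step 4: the transfer factor.} It remains to show that $\Delta(Y)=\Delta_v(\exp Y,\gamma(Y))$ is constant. It is locally constant by (T3), and it is invariant under the real Weyl group of $\Spin(2m-1,1)$. Modulo that group there are two chambers, separated by the wall $\vartheta_{m-1}=0$.

At a general point of this wall, $\exp Y$ is regular in $H$. So the stable orbital integral of any transfer is continuous there. Apply this to a nonzero function $f\ge0$ which is bi-invariant under $K_\infty$. Its orbital integral is $|\Dt(i\vartheta)|$ times a continuous function of $t$ which is not identically zero. So $\Delta$ takes the same value on both sides of the wall. By our normalization, this value is $\pm1$.

Now let $v\ne v_0$. The functions $f_{h,v}$ and $\varphi_{h,v}$ are the characters in \eqref{characters}. Take $Y=i\vartheta$ with $\vartheta\in(-\pi,\pi)^m$. Both normalized orbital integrals are nonzero algebraic multiples of $P_{a_v}(Y)|D(Y)|/D(Y)$. Steps 1 and 4 apply as before, with all eigenlines interchanged in pairs and with the wall $\vartheta_m=0$.
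\end{proof}

\subsection{The finite places}\label{finite}
Only finitely many classes in $F^\times/F^{\times2}$ are squares at $S$ and have even valuation outside $S\cup\{\q\}$. Each of them, other than $1$ and $\varpi$, is a non-square at some place which splits in $E$. We add such places to $S$, which does not change $\Gamma$. Since $\varpi$ is negative, we then have:
\begin{equation}\label{spinor}
\parbox{0.85\textwidth}{\emph{A totally positive element of $F$ which is a square at $S$, and has even valuation outside $S\cup\{\q\}$, is a square.}}
\end{equation}

By the product formula, $\eta_\q(-1)=(-1)^{[F:\Q]}=1$. So there is a character $\chi$ of $\ker\eta_\q$, of finite order, with $\chi(z^2)=\eta_\q(z)$ for all $z\in F_\q^\times$.

We define functions $\varphi_v$ on $H(F_v)$ which transform under scalars by $\eta_v$. Haar measures are chosen to give compact open subgroups rational volume.
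\begin{itemize}
\item For $v\in S$, let $\varphi_v$ be the characteristic function of $F_v^\times K_v$.
\item For $v\notin S\cup\{\q\}$, let $\varphi_v$ be supported on $F_v^\times H(O_v)$ and equal to $1$ on $H(O_v)$.
\item At $\q$, let $EP$ be the Euler--Poincar\'e function of $\SO(V_\q)$. Put $\varphi_\q(x)=\chi(\nu(x))\,EP(x)$ if $\eta_\q(\nu(x))=1$, and $\varphi_\q(x)=0$ otherwise.
\end{itemize}
All of these have $\alpha$-invariant stable orbital integrals. For $v\in S$, this uses our assumption on the normalizer of $K_v$.

\begin{prop}\label{finitematching}
There is a function $f_{\mathrm{fin}}=\bigotimes_vf_v$ on $\Gt(\A_f)$ with the following properties.
\begin{enumerate}
\item Each $f_v$ matches $\varphi_v$.
\item $f_\q$ has zero transfer to every local datum inequivalent to $\mathbf H_\delta$.
\item $f_{\mathrm{fin}}=\sum_{i=1}^kc_i\,\mathbf 1_{\gamma_iU_i}/\vol(U_i)$, where $c_i\in\Qbar$ and the pairs $(\gamma_i,U_i)$ are as in \S\ref{ballsetup}.
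\end{enumerate}
\end{prop}

\begin{proof}
\emph{Existence.} For $v\notin S\cup\{\q\}$, by (E1) we may take $f_v$ to be a root of unity times the characteristic function of $G(O_v)\sigma$. The root of unity is $1$ for almost all $v$. For $v\in S$, we use (E3).

So at every place $v\ne\q$ there is a nonzero $\alpha$-invariant transfer; at the real places this is Proposition \ref{realmatching}. By (T4), $b_v=1$ for $v\ne\q$. Applying (T1) to the pair $(\alpha\beta_0,\gamma_0)$ gives $b_\q=1$.

The function $\varphi_\q$ is cuspidal and is supported where $\eta_\q\circ\nu=1$. Its stable orbital integrals are therefore invariant under both generators of the automorphism group. By (E4), there is a function $f_\q$ satisfying (1) and (2).

\emph{Support.} Let $v\in S\cup\{\q\}$. Call $\gamma\in\Gt(F_v)$ \emph{compact} if the eigenvalues of $\gamma^2$ are units. The compact elements form an open and closed set, which is a union of stable classes. An element is compact if and only if its norms have compact image in $\SO_{2m}(F_v)$, and $\varphi_v$ is supported on elements with compact image. So we may restrict $f_v$ to the compact elements without losing (1) or (2).

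\emph{Algebraicity.} Fix the support of $f_v$ and an open subgroup under which it is invariant. Conditions (1) and (2) become linear equations in finitely many values of $f_v$. For (1), the coefficients and constant terms are algebraic by (T2). For (2), the equations are homogeneous, and transfer factors vary by roots of unity within a stable class, so they too can be written with algebraic coefficients. The system has a complex solution, so it has an algebraic one.

\emph{Decomposition.} Every compact element lies in a compact open subgroup of $G^+(F_v)$. So $f_v$ is a finite sum of $\Qbar$-valued functions, each supported in one such subgroup $J$. Each summand is a combination of characteristic functions of cosets of a normal open subgroup of $J$, which we may take as small as we wish. This gives (3).
\end{proof}

Note that $f_{\mathrm{fin}}$ does not depend on the weight $a$.

\section{The comparison and its consequences}\label{conclusion}

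\begin{itemize}
\item In \S\ref{hyperbolicside}, we express the new torsion through a stable trace formula.
\item In \S\ref{ballside}, we do the same for the ball quotients.
\item In \S\ref{reciprocity}, we deduce numerical reciprocity.
\end{itemize}

\subsection{The hyperbolic side}\label{hyperbolicside}
Put $\varphi=\varphi_h\otimes\bigotimes_{v\nmid\infty}\varphi_v$.

\begin{prop}\label{hyperbolic}
There is $c\in\Q^\times$ such that, for all $h$,
$$S^{H^*}(\varphi^*)=c\sum_s(-1)^{\dim s}\,\Theta(Y_s,M_a;h).$$
\end{prop}

\begin{proof}
The function $\varphi_\q$ is the product of $EP$ and a stable class function. By (E5), its proper endoscopic transfers vanish. So (E2) gives
$$S^{H^*}(\varphi^*)=\int_{\SO(V)(F)\backslash\SO(V)(\A)}\ \sum_{\beta\in\SO(V)(F)}\varphi(x^{-1}\tilde\beta x)\,dx,$$
where $\tilde\beta\in H(F)$ is any lift of $\beta$. By \eqref{spinor}, only elements of trivial spinor norm contribute. We may therefore take $\tilde\beta\in\Spin(V)(F)$, and then $\chi(\nu(\tilde\beta))=1$.

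Let $K'$ be the image in $\SO(V)(\A_f^{\q})$ of the support of $\bigotimes_{v\nmid\q\infty}\varphi_v$. Decompose the domain of integration into orbits of the open subgroup $\SO(V)(F_\infty)^0\times\SO(V_\q)\times K'$. There are finitely many orbits, and they are represented by elements $x\in\SO(V)(\A_f^\q)$.

Let $\Gamma^x$ and $Y^x_s$ be defined by the conjugate level $xK_vx^{-1}$. Unfolding the definition of $EP$ turns the integral over the orbit of $x$ into a sum over $\Gamma^x$-orbits of faces of the building. By strong approximation, these orbits are represented by the faces of one chamber. Elements of $\Spin(V_\q)$ fix pointwise the faces which they stabilize. So the orbit of $x$ contributes a fixed positive rational multiple of
\begin{equation}\label{component}
\sum_s(-1)^{\dim s}\,\Theta(Y^x_s,M_a;h).
\end{equation}

The same unfolding identifies \eqref{component}, up to a fixed factor, with the trace formula for $\Spin(V)$ applied to $\varphi_h\otimes EP\otimes\bigotimes_{v\ne\q}\mathbf 1_{xK_vx^{-1}}$. By (E2) and (E5), this trace depends only on stable orbital integrals. These are unchanged by conjugation by $x$. So \eqref{component} is independent of $x$.
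\end{proof}

\subsection{The side of the ball quotients}\label{ballside}
Let $(c_i,\gamma_i,U_i)$ be as in Proposition \ref{finitematching}. Let $g_i$ be the automorphism of $X_i=X_{U_i}$ defined by $\gamma_i$.

\begin{thm}\label{comparison}
For every weight $a$ there is $c(a)\in\Qbar^\times$ such that
$$\sum_s(-1)^{\dim s}\log\tau(Y_s,M_a)=c(a)\sum_{i=1}^kc_i\log\tau_{g_i}(X_i,\mathcal W_a).$$
\end{thm}

\begin{proof}
There are finitely many quadratic characters $\delta'$ which are unramified at the finite places outside $S\cup\{\q\}$. Let $Z_0\subset Z(\A_f)$ be an open subgroup contained in every $U_i$ and in the kernel of every such $\omega_{\delta'}$.

By Chebotarev's theorem, $Z(\A_f)/Z(F)Z_0$ has representatives $z_1,\dots,z_n$, each supported at a single split place outside $S$. Put
$$f(x)=\frac1n\sum_{j=1}^n\omega(z_j)\,(f_h\otimes f_{\mathrm{fin}})(z_jx).$$
The averaging projects onto the central character $\omega$. Hence
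\begin{equation}\label{balltrace}
\tr\big(f\mid L^2(G(F)\backslash G(\A))\big)=\sum_ic_i\,\Theta_{g_i}(X_i,\mathcal W_a;h).
\end{equation}

We now apply (E2). By Proposition \ref{finitematching}(2), only data which are equivalent to $\mathbf H_\delta$ at $\q$ can contribute. These are the $\mathbf H_{\delta'}$ with $\delta'_\q=\delta_\q$. By (E1), we may also assume that $\delta'$ is unramified at the finite places outside $S\cup\{\q\}$.

At a split place, the Satake parameters which come from $\mathbf H_{\delta'}$ have determinant $\delta'(\mathrm{Frob}_v)$. So by (E1), translation by $z_j$ multiplies the transfer to $\mathbf H_{\delta'}$ by $\omega_{\delta'}(z_j)$. The transfer of $f$ therefore vanishes unless $\omega_{\delta'}=\omega$, that is, unless $\delta'\in\{\delta,\delta\eta\}$. Since $\eta_\q\neq1$, only $\delta'=\delta$ remains. For this datum, the averaging does not change the transfer.

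By Propositions \ref{realmatching} and \ref{finitematching}, the trace \eqref{balltrace} is thus a nonzero algebraic multiple of $S^{H^*}(\varphi^*)$, and the multiple does not depend on $h$. By Proposition \ref{hyperbolic}, the asserted relation holds among the $\Theta(\,\cdot\,;h)$ for every $h$. By \S\ref{defs}, it holds among the analytic torsions.
\end{proof}

\subsection{Numerical reciprocity}\label{reciprocity}
Put $U=\bigcap_iU_i$. Let $\Sigma$ be the set of primes which lie below $S\cup\{\q\}$, or divide the order of some $g_i$, or divide some index $[U_i:U]$. It is finite and independent of the coefficients.

\begin{thm}\label{eigensystem}
Let $M$ be any spinorial representation, and let $\ell\notin\Sigma$. If $\ord_\ell RT^{\mathrm{new}}(\Gamma,M)\ne0$, then for some weight $a$ of $M$, a self-dual mod $\ell$ eigensystem occurs in $H^*(X_U,\loc_a)$.
\end{thm}

\begin{proof}
Suppose that no such eigensystem occurs. The covering $X_U\to X_i$ has degree prime to $\ell$, so none occurs in $H^*(X_i,\loc_a)$ either. By Proposition \ref{ballunit}, $\log\tau_{g_i}(X_i,\mathcal W_a)\in\Lambda_\ell$ for every $i$ and every weight $a$ of $M$.

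Sum Theorem \ref{comparison} over the weights of $M$, with multiplicity, and apply Theorem \ref{muller} to each $Y_s$. This gives $\log RT^{\mathrm{new}}(\Gamma,M)\in\Lambda_\ell$. By Lemma \ref{baker}, $\ord_\ell RT^{\mathrm{new}}(\Gamma,M)=0$.
\end{proof}

\begin{thm}\label{galois}
There is a constant $C$, depending only on $\Gamma$, with the following property. Suppose that $\ell$ and the weights of $M$ satisfy \eqref{regular}, and that $\ord_\ell RT^{\mathrm{new}}(\Gamma,M)\ne0$. Then for some weight $a$ of $M$ there is an automorphic representation $\pi$ of $G$, of weight $a$, level $U$ and central character $\omega$, such that the reduction of $r_\pi$ at some place above $\ell$ satisfies \eqref{selfdual}.
\end{thm}

\begin{proof}
We use the vanishing theorem of Lan and Suh \cite[\S8]{LS}, in the following weakened form. For a compact Shimura variety of PEL type, there is a constant $C$ such that the Betti cohomology over $\Z_\ell$ is torsion-free whenever
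\begin{itemize}
\item the highest weight of the coefficients is at distance at least $C$ from the walls, and
\item $\ell$ is a prime of good reduction which exceeds $C$ times the size of that weight.
\end{itemize}

The manifold $X_U$ has a finite cover, independent of $a$, which is a union of components of such a Shimura variety for the unitary similitude group of $V\otimes_FE$. We choose the cover so that it trivializes the twist by $\omega$. Enlarge $C$ so that \eqref{regular} implies the two conditions above, and also implies that $\ell\notin\Sigma$ and that $\ell$ does not divide the degree of the cover.

For such $\ell$, the reduction of $W_a$ is irreducible, so its lattice is unique up to scaling at each place above $\ell$. Hence $H^*(X_U,\loc_a)$ is torsion-free, and $\T$ is flat over $R$.

The self-dual eigensystem of Theorem \ref{eigensystem} is therefore the reduction of an eigensystem in characteristic zero. By Matsushima's formula, the latter belongs to an automorphic representation $\pi$ as in \S\ref{charzero}.

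Self-duality modulo $\ell$ says that $\bar r_\pi$ and $\bar r_\pi^\vee\otimes\bar\epsilon^{\,1-2m}$ have the same characteristic polynomials of Frobenius at almost all places of $E$ which are split over $F$. These places have density one, so the two semisimple representations are isomorphic. Together with \eqref{polarized}, this proves \eqref{selfdual}.
\end{proof}

\begin{thebibliography}{LMW}

\bibitem[A]{A} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publications 61, 2013.

\bibitem[AC]{AC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Annals of Mathematics Studies 120, 1989.

\bibitem[Ash]{Ash} A. Ash, \emph{Galois representations attached to mod $p$ cohomology of $\GL(n,\Z)$}, Duke Math. J. 65 (1992).

\bibitem[Ba]{Ba} A. Baker, \emph{Transcendental number theory}, Cambridge University Press, 1975.

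\bibitem[BL]{BL} N. Bergeron, M. Lipnowski, \emph{Twisted limit formula for torsion and cyclic base change}, arXiv:1409.6749.

\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

\bibitem[BZ]{BZ} J.-M. Bismut, W. Zhang, \emph{Milnor and Ray--Singer metrics on the equivariant determinant of a flat vector bundle}, Geom. Funct. Anal. 4 (1994).

\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem[CV]{CV} F. Calegari, A. Venkatesh, \emph{A torsion Jacquet--Langlands correspondence}, Ast\'erisque 409 (2019).

\bibitem[CH]{CH} G. Chenevier, M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).

\bibitem[Fr]{Fr} D. Fried, \emph{Analytic torsion and closed geodesics on hyperbolic manifolds}, Invent. Math. 84 (1986).

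\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[Hi]{Hi} H. Hida, \emph{Global quadratic units and Hecke algebras}, Doc. Math. 3 (1998), 273--284.

\bibitem[J]{J} J. C. Jantzen, \emph{Darstellungen halbeinfacher algebraischer Gruppen und zugeordnete kontravariante Formen}, Bonner Math. Schriften 67 (1973).

\bibitem[Ko]{Ko} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).

\bibitem[KS]{KS} R. Kottwitz, D. Shelstad, \emph{Foundations of twisted endoscopy}, Ast\'erisque 255 (1999).

\bibitem[La1]{La1} J.-P. Labesse, \emph{Stable twisted trace formula: elliptic terms}, J. Inst. Math. Jussieu 3 (2004).

\bibitem[La2]{La2} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in \emph{On the stabilization of the trace formula}, International Press, 2011.

\bibitem[LS]{LS} K.-W. Lan, J. Suh, \emph{Vanishing theorems for torsion automorphic sheaves on compact PEL-type Shimura varieties}, Duke Math. J. 161 (2012), 1113--1170.

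\bibitem[LMW]{LMW} B. Lemaire, C. M\oe glin, J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: r\'eductions}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[LW]{LW} B. Lemaire, J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: le cas o\`u le groupe endoscopique elliptique non ramifi\'e est un tore}, in \emph{Representation theory, number theory, and invariant theory}, Birkh\"auser, 2017.

\bibitem[L1]{L1} M. Lipnowski, \emph{The equivariant Cheeger--M\"uller theorem on locally symmetric spaces}, J. Inst. Math. Jussieu 15 (2016), 165--202. Appendix B is in the corrected arXiv version.

\bibitem[L2]{L2} M. Lipnowski, \emph{Equivariant torsion and base change}, arXiv:1312.2540.

\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progress in Mathematics 316--317, Birkh\"auser, 2016.

\bibitem[Mu]{Mu} W. M\"uller, \emph{Analytic torsion and R-torsion for unimodular representations}, J. Amer. Math. Soc. 6 (1993), 721--753.

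\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Shi]{Shi} G. Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton University Press, 1971.

\bibitem[TV]{TV} D. Treumann, A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\end{thebibliography}

\end{document}
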